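\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sur}{\operatorname{Sur}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Elliptic manifolds without entire submersions}
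\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\geq 2$ we construct a closed discrete subset of $\bC^n$ whose complement is elliptic in the sense of Gromov, but admits no holomorphic submersion from $\bC^m$ when $n\leq m\leq 3n/2-1$. The homotopy principle for holomorphic submersions from Stein manifolds therefore fails for elliptic targets, in every relative dimension. This solves a problem posed by Forstneri\v{c} in 2004.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic map is a submersion if its differential is everywhere surjective. Our subject is the existence of such maps from a Stein manifold to a target which receives an abundance of holomorphic maps. We show that critical points can be impossible to remove, even when topology offers no obstruction. We first review the known positive results. A general reference is \cite{Book}.

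\subsection{Submersions from Stein manifolds}

Let $X$ be a Stein manifold of dimension $m$, and $Y$ a complex manifold of dimension $n\leq m$. A continuous map $f\colon X\to Y$ can only be homotopic to a holomorphic submersion if there is a surjection of complex vector bundles
\begin{equation}\label{formal}
TX\longrightarrow f^*TY.
\end{equation}
One says that the homotopy principle holds if this condition is also sufficient.

For $m=1$ and $Y=\bC$ the homotopy principle is a theorem of Gunning and Narasimhan \cite{GN}. Forstneri\v{c} \cite{F03} proved it for $Y=\bC^n$ and $m>n$, and in \cite{F04} he isolated the property of the target on which the proof depends. The manifold $Y$ has \emph{Property $S_m$} if submersions to $Y$, defined near certain special compact convex subsets of $\bC^m$, can be uniformly approximated by submersions $\bC^m\to Y$. This property is equivalent to the homotopy principle with approximation for all Stein sources of dimension $m$ \cite[Theorem 2.1]{F04}. It implies in particular that at least one submersion $\bC^m\to Y$ exists.

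Property $S_m$ holds for all $m>\dim Y$ when $Y$ is an affine or projective space, a Grassmannian, a complex torus or a Hopf manifold \cite{F04}. It also holds in this range for quasi-projective manifolds covered by Zariski open copies of affine space, and for complements in these of algebraic subsets of codimension at least two \cite{F06}.

\subsection{Elliptic manifolds}

A \emph{dominating spray} on $Y$ is a holomorphic map from the total space of a holomorphic vector bundle over $Y$ to $Y$, whose restriction to the fibre over each point $y$ sends the origin to $y$ and is a submersion there. Following Gromov \cite{Gr}, a manifold with a dominating spray is called \emph{elliptic}. It is \emph{subelliptic} if it has finitely many sprays which dominate jointly. It is \emph{Oka} if holomorphic maps to it from neighbourhoods of compact convex subsets of Euclidean spaces can be approximated by entire maps. There are implications
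\[
\text{elliptic}\implies\text{subelliptic}\implies\text{Oka}.
\]

All the examples above are subelliptic. This led Forstneri\v{c} to ask whether every subelliptic manifold $Y$ has Property $S_m$ for all $m>\dim Y$ \cite[Problem 1]{F04}. Later he showed that a connected Oka manifold of dimension $n$ is always the image of a holomorphic map from $\bC^n$, and asked whether this map can be taken to be locally biholomorphic \cite[Section 1]{F17}.

\subsection{Unavoidable critical points}

Our main result answers both questions in the negative.

\begin{thm}\label{main}
For each $n\geq 2$ there is a closed discrete subset $E\subset\bC^n$ whose complement $Y=\bC^n\setminus E$ has the following properties.
\begin{itemize}
\item[(i)] There is a dominating spray $Y\times\bC^{2n}\to Y$. In particular $Y$ is elliptic.
\item[(ii)] If $n\leq m\leq \tfrac32 n-1$, there is no holomorphic submersion $\bC^m\to Y$.
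\end{itemize}
\end{thm}

The condition \eqref{formal} holds for every map $\bC^m\to Y$ with $m\geq n$. Taking $n=2d+2$ we obtain the following.

\begin{cor}\label{cor}
For each $d\geq 0$ there is an elliptic manifold $Y$ of dimension $2d+2$ for which both Property $S_m$ and the homotopy principle for submersions fail when $m=\dim Y+d$.
\end{cor}

The first case with fibres of positive dimension is an elliptic fourfold which admits no submersion from $\bC^5$.

\subsection{A derivative estimate}

Part (ii) of Theorem \ref{main} comes from an estimate of Landau type. For a linear map $L\colon\bC^m\to\bC^n$ with $m\geq n$ we write $\nu(L)$ for the $n$-th singular value. This is the radius of the largest ball about the origin contained in the image of the unit ball.

\begin{thm}\label{landau}
The set $E$ of Theorem \ref{main} can be chosen so that the following holds whenever $n\leq m\leq\tfrac32 n-1$. For each compact set $K\subset\bC^n$ there is a constant $M$ such that every holomorphic submersion $F$ from the unit ball of $\bC^m$ to $\bC^n\setminus E$ with $F(0)\in K$ satisfies
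\[\nu(dF_0)\leq M.\]
\end{thm}

In Section \ref{range} we check that no Oka domain in $\bC^n$ satisfies such an estimate when $m\geq 3n/2$. The range of dimensions in Theorem \ref{landau} is therefore optimal for even $n$.

The proof rests on a birational self-map $G$ of $\bC^n$ whose differential is homotopically non-trivial on the set where it is invertible. The non-triviality is detected in degree $2\lfloor n/2\rfloor-1$, which is high enough to survive the addition of $m-n$ variables. As a result, maps which factor through the relevant part of $G$ cannot be approximated by submersions. On the other hand, since $G$ is birational, any map of full rank into the image of a closed ball does factor through $G$. We build the spray in stages, so that on a large compact set it takes values in an image of this kind, and we place the new points of $E$ outside that image.

\subsection{Relation to earlier work}

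\subsubsection{Work of Rosay and Rudin}

Rosay and Rudin \cite[Theorem 4.5]{RR} constructed discrete subsets of $\bC^n$ which meet the image of every non-degenerate entire map. Winkelmann \cite{Wi} extended this to Stein manifolds, and Du \cite{Du} has recently used such sets to give counterexamples in Oka theory. We borrow two devices from \cite[Section 4]{RR}: the selection of a finite set which meets every member of a normal family, and a descending induction over concentric balls. The complement of a set which is unavoidable in their sense is never Oka. Our task is to block submersions while leaving room for all other maps.

\subsubsection{Recent results in Oka theory}

An, Du, Guo, Wang and Xie \cite{ADGWX} have shown that a manifold is Oka as soon as each of its points is the image of a regular point of some entire map. Theorem \ref{main} shows that these maps cannot in general be made regular everywhere. In the other direction, the approximation theorem for locally biholomorphic maps to $\bC^n$ is established in the preprint \cite{Eq}, so the failure we find for $m=n$ is caused by the target. Since Oka manifolds need not be subelliptic \cite{Ku}, an Oka example would not be enough to solve \cite[Problem 1]{F04}. This is why we construct a spray.

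\subsubsection{Other techniques}

The map of Section \ref{modelsec} is an affine modification in the sense of Kaliman and Zaidenberg \cite{KZ}. We move it into position using the theory of Anders\'en and Lempert \cite{AL}, in the form given by Forstneri\v{c} and Rosay \cite{FR}. In Section \ref{sprays} we control the preimage of a finite set by expressing our maps in terms of generators of an ideal. This method goes back to Forster and Ramspott \cite{FRa} and was developed in \cite{F01}.

\subsection{Further directions}

\subsubsection{Stein and compact targets}

The manifolds of Theorem \ref{main} are neither Stein nor compact. We do not know whether there are examples of either kind. Our construction depends on compact sets which are far from holomorphically convex, so a Stein example would seem to need a different mechanism.

\subsubsection{Odd dimensions}

When $n$ is odd, Theorem \ref{landau} and Section \ref{range} leave one value undecided, namely $m=(3n-1)/2$. Our argument would cover it if the map of Proposition \ref{model} could be replaced by one whose differential is non-trivial in degree $n$.

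\section{Preliminaries}

This section fixes notation and collects some standard tools. Until Section \ref{range} we fix $n\geq2$ and put
\[
c=\lfloor n/2\rfloor,\qquad m=n+c-1.
\]
Thus $m$ is the largest dimension allowed in Theorem \ref{main}. It is enough to prove Theorems \ref{main} and \ref{landau} for this value, because a submersion from a space of smaller dimension can be composed with an orthogonal projection.

\subsection{Notation}

We write $D(\rho)\subset\bC^n$ for the closed ball of radius $\rho$ about the origin, and $B(r)\subset\bC^m$ for the open ball of radius $r$. Spaces of holomorphic maps carry the topology of locally uniform convergence.

A \emph{regular point} of a holomorphic map is a point where its differential is surjective. A map $B(r)\to\bC^n$ is \emph{non-degenerate} if it has a regular point. Its regular points are then the complement of a proper analytic subset, so they form a connected dense open set. A \emph{section} of a map $f$ over an open set $U\subset\bC^n$ is a holomorphic map $\sigma$ on $U$ with $f\circ\sigma=\id$. Note that $\sigma(U)$ consists of regular points of $f$.

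\subsection{Sections}

We need two elementary facts about the existence of sections.

\begin{lemma}\label{nearid}
Let $G\colon\bC^n\to\bC^n$ be holomorphic, with $|G-\id|\leq\eps\leq 1/4$ on $D(\rho+2)$. Then $G$ has a section $\sigma$ over $\inte D(\rho+1)$ such that $|\sigma-\id|\leq\eps$, and $\|dG\|\leq2$ on the image of $\sigma$.
\end{lemma}

\begin{proof}
The Cauchy estimates give $\|dG-I\|\leq1/2$ on $D(\rho+3/2)$, so $G$ is injective and locally biholomorphic there. If $|y|<\rho+1$, then $x\mapsto y+x-G(x)$ is a contraction of the closed ball of radius $1/2$ about $y$. Let $\sigma(y)$ be its fixed point.
\end{proof}

\begin{lemma}\label{finite}
Let $\cF$ be a compact set of holomorphic maps $B(r)\to\bC^n$, and let $\Sigma\subset\bC^n$ be any subset. Suppose that each $f\in\cF$ has a regular point in $f^{-1}(\Sigma)$. Then there are a finite set $A\subset\Sigma$ and a number $\delta>0$ such that each $f\in\cF$ has a section over the open ball of radius $\delta$ about some point of $A$.
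\end{lemma}

\begin{proof}
Let $x$ be a regular point of $f$ with $f(x)\in\Sigma$. The restriction of $f$ to a suitable $n$-dimensional affine subspace through $x$ is biholomorphic near $x$. By a rescaled form of Lemma \ref{nearid}, all maps close to $f$ then have sections over one fixed ball about $f(x)$. Finitely many of these neighbourhoods cover $\cF$.
\end{proof}

\subsection{Automorphisms}

The union of two disjoint compact convex sets is polynomially convex. The following is therefore a special case of \cite[Theorem 2.3]{FR}.

\begin{thm}[\cite{FR}]\label{FRthm}
Let $K_1,K_2\subset\bC^n$ be disjoint compact convex sets, and let $\alpha_1,\alpha_2$ be invertible complex affine maps such that $\alpha_1(K_1)$ and $\alpha_2(K_2)$ are disjoint. Then for each $\eta>0$ there is a holomorphic automorphism $\Phi$ of $\bC^n$ with $|\Phi-\alpha_i|<\eta$ on $K_i$ for $i=1,2$.
\end{thm}

\subsection{Topological facts}\label{top}

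Cohomology is taken with rational coefficients. Let $\Sur(m,n)$ denote the manifold of surjective linear maps $\bC^m\to\bC^n$. It is connected, and is homotopy equivalent to the Stiefel manifold $U(m)/U(c-1)$. We use the following consequences of Borel's computation of the cohomology of these spaces \cite{Bo}.

\begin{itemize}
\item[(T1)] For $l\geq c$ there are non-zero primitive classes $\omega_l\in H^{2c-1}(\GL_l(\bC))$, which are compatible with the inclusions $g\mapsto\diag(g,1)$.
\item[(T2)] There is a class $\theta\in H^{2c-1}(\Sur(m,n))$ whose pullback under the map $\GL_n(\bC)\to\Sur(m,n)$ given by $g\mapsto(g,0)$ is $\omega_n$.
\end{itemize}

Indeed, $\omega_m$ is pulled back from $\Sur(m,n)$ by the map which takes the first $n$ rows of a matrix, and (T2) follows by restriction to $\GL_n(\bC)$.

We also need the Lefschetz theorem for complements of hypersurfaces.

\begin{thm}[\cite{HL}]\label{lef}
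Let $U$ be the complement of an algebraic hypersurface in a complex projective space, and let $\Lambda$ be a general linear subspace. Then the restriction map $H^i(U)\to H^i(U\cap\Lambda)$ is injective for $i\leq\dim\Lambda$.
\end{thm}

\section{Modifications}

Here we introduce a class of self-maps of $\bC^n$ through which other maps can be lifted. We describe a topological obstruction to approximation by submersions, and show that it is carried by a map in this class.

\subsection{The lifting property}

The following definition records the two features of birational morphisms that we need. No properness is assumed.

\begin{defn}\label{moddef}
A holomorphic map $G\colon\bC^n\to\bC^n$ is a \emph{modification} if it satisfies the following conditions.
\begin{itemize}
\item[(M1)] If $x$ is a regular point of $G$, then $x$ is the only preimage of $G(x)$.
\item[(M2)] If $K\subset\bC^n$ is compact, and $F\colon B(r)\to\bC^n$ is a non-degenerate holomorphic map with values in $G(K)$, then $F=G\circ\varphi$ for some holomorphic map $\varphi\colon B(r)\to\bC^n$ with values in $K$.
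\end{itemize}
\end{defn}

Automorphisms are modifications. The map $\varphi$ in (M2) is again non-degenerate, and it follows that a composite of modifications is a modification.

\subsection{Essential cycles}

We write $|\Gamma|$ for the support of a singular cycle $\Gamma$.

\begin{defn}
Let $G\colon\bC^n\to\bC^n$ be holomorphic. A singular $(2c-1)$-cycle $\Gamma$ in the set of regular points of $G$ is \emph{essential for $G$} if
\[\langle (dG)^*\omega_n,\Gamma\rangle\neq0.\]
\end{defn}

\begin{example}
Let $n=2$ and $G(z,w)=(z,zw)$. Then $c=1$, and a loop is essential precisely when the Jacobian determinant $z$ has non-zero winding number along it.
\end{example}

\begin{lemma}\label{inv}
Suppose that $\Gamma$ is essential for $G$.
\begin{itemize}
\item[(i)] It is essential for every holomorphic map which is close enough to $G$ on a given neighbourhood of $|\Gamma|$.
\item[(ii)] It is essential for $\Psi\circ G$ whenever $\Psi$ is an automorphism of $\bC^n$.
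\item[(iii)] Let $H\colon\bC^n\to\bC^n$ be a holomorphic map with a section $\sigma$ over an open ball containing $|\Gamma|$. Then $\sigma(\Gamma)$ is essential for $G\circ H$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i) the two differentials are homotopic as maps $|\Gamma|\to\GL_n(\bC)$. In (ii) and (iii) the chain rule multiplies $dG_x$ by $d\Psi_{G(x)}$ and $dH_{\sigma(x)}$ respectively. These factors are invertible for all $x$ in a ball containing $|\Gamma|$, so they are homotopic to the constant map $I$.
\end{proof}

The reason for the definition is the next lemma. When $c=1$ it is a form of Hurwitz's theorem.

\begin{lemma}\label{obs}
Let $U\subset\bC^n$ be an open ball containing an essential cycle for $G$, and let $\varphi\colon B(r)\to\bC^n$ be a holomorphic map with a section over $U$. Then $G\circ\varphi$ is not a limit of submersions $B(r)\to\bC^n$.
\end{lemma}

\begin{proof}
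Let $\Gamma$ be the cycle and $\sigma$ the section. For any submersion $F\colon B(r)\to\bC^n$, the map
\[h_F\colon U\to\Sur(m,n),\qquad h_F(x)=dF_{\sigma(x)},\]
has contractible domain. Thus $\langle h_F^*\theta,\Gamma\rangle=0$.

If $F$ is close enough to $G\circ\varphi$, the restriction of $h_F$ to $|\Gamma|$ is homotopic in $\Sur(m,n)$ to $x\mapsto dG_x\circ d\varphi_{\sigma(x)}$. The map $x\mapsto d\varphi_{\sigma(x)}$ sends all of $U$ into $\Sur(m,n)$, so it is homotopic to the constant map $(I,0)$. Hence the restriction of $h_F$ is homotopic to $x\mapsto(dG_x,0)$. By (T2) we get $\langle h_F^*\theta,\Gamma\rangle=\langle(dG)^*\omega_n,\Gamma\rangle\neq0$, a contradiction.
\end{proof}

\subsection{A determinantal model}\label{modelsec}

The inequality $2c\leq n$ enters the proof at this point only.

\begin{prop}\label{model}
There is a modification $G_0$ which has an essential cycle, and which maps its set of regular points onto a dense subset of $\bC^n$.
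\end{prop}

\begin{proof}
Consider the vector space
\[V=\Mat_{c\times c}(\bC)\times\bC^c\times\bC^n,\]
and write $P(y)$ and $b(y)$ for the first two components of $y\in V$. The last factor is there only to ensure that $\dim V>n$. Let $\Lambda\subset V$ be an affine subspace of dimension $n$, let $\Lambda_0$ be the parallel linear subspace, and put
\[\Lambda^*=\{y\in\Lambda:\det P(y)\neq0\}.\]
We claim that a general $\Lambda$ has two properties:
\begin{itemize}
\item[(a)] for each $w\in\bC^c$, the linear map $\Lambda_0\to\bC^c$ given by $y\mapsto P(y)w-b(y)$ is surjective;
\item[(b)] the class $P^*\omega_c\in H^{2c-1}(\Lambda^*)$ is non-zero.
\end{itemize}
If (a) fails, then $\Lambda_0$ is annihilated by the linear form $\xi^{T}(P(y)w-b(y))$ for some pair $(w,[\xi])\in\bC^c\times\bP^{c-1}$. This form is non-zero on $V$, so for a fixed pair the subspaces it annihilates have codimension $n$ in the Grassmannian. The pairs form a variety of dimension $2c-1<n$, which proves (a).

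For (b), the set $\{\det P\neq0\}\subset V$ is the complement of a hypersurface in the projective completion of $V$, and $P$ is a homotopy equivalence from this set to $\GL_c(\bC)$. Since $2c-1\leq n$, the claim follows from (T1) and Theorem \ref{lef}.

Now put $f(y,w)=P(y)w-b(y)$, and define
\[W=\{(y,w)\in\Lambda\times\bC^c: f(y,w)=0\},\qquad G_0\colon W\to\Lambda,\quad G_0(y,w)=y.\]
By (a), the map $f$ is a submersion, and the projection $(y,w)\mapsto w$ makes $W$ a holomorphic affine bundle of rank $n-c$ over $\bC^c$. This bundle has a section by Cartan's Theorem B, and is then trivial by Grauert's theorem. So $W$ is biholomorphic to $\bC^n$. We identify both $W$ and $\Lambda$ with $\bC^n$.

Let $W^*$ be the preimage of $\Lambda^*$. The map $G_0\colon W^*\to\Lambda^*$ is biholomorphic, with inverse $y\mapsto(y,P(y)^{-1}b(y))$. Every other non-empty fibre of $G_0$ is an affine space of positive dimension. Thus $W^*$ is the set of regular points, its image is dense, and (M1) holds.

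Let $F$ and $K$ be as in (M2). Since $F$ is non-degenerate, $F^{-1}(\Lambda^*)$ is the complement of a proper analytic subset of $B(r)$. There $F$ has a unique lift, which is holomorphic and takes values in $K$. The Riemann extension theorem extends this lift to $B(r)$, so (M2) holds.

It remains to find an essential cycle. Let $\iota$ be the inclusion of $W$ in $\Lambda\times\bC^c$, and choose a continuous right inverse $\tau$ of $df$ along $W$. Then $(d\iota,\tau)$ is a map $W\to\GL_{n+c}(\bC)$, and it is homotopic to the constant map $I$ because $W$ is contractible. Along $W$ we have the identity
\[
\begin{pmatrix}I_n&0\\ \partial_yf&P\end{pmatrix}\cdot(d\iota,\tau)=\begin{pmatrix}dG_0&*\\0&I_c\end{pmatrix}.
\]
It follows that $\diag(I_n,P)$ and $\diag(dG_0,I_c)$ are homotopic as maps $W^*\to\GL_{n+c}(\bC)$. The first is conjugate to $\diag(P,I_n)$ by a constant matrix. By (T1) we conclude that $(dG_0)^*\omega_n=P^*\omega_c$ on $W^*\cong\Lambda^*$. This class is non-zero by (b), so it pairs non-trivially with some cycle.
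\end{proof}

\subsection{Moving the model}

We can place an essential cycle in any given ball, while staying close to the identity on a convex set disjoint from it.

\begin{lemma}\label{move}
Let $K\subset\bC^n$ be compact and convex, let $U$ be a closed ball disjoint from $K$, and let $\eta>0$. Then there is a modification $H$ with $|H-\id|<\eta$ on $K$, and an essential cycle $\Gamma$ for $H$, such that both $|\Gamma|$ and $H(|\Gamma|)$ lie in $\inte U$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be an essential cycle for $G_0$. Choose closed balls $B_0,B_1\subset\bC^n$ with $|\Gamma_0|\subset\inte B_0$ and $G_0(B_0)\subset B_1$. Choose a regular point $p$ of $G_0$ with $G_0(p)\notin B_1$, and note that $p\notin B_0$. Let $K'$ be a compact convex neighbourhood of $K$ disjoint from $U$.

For $\delta>0$ define affine maps
\[\alpha(x)=p+\delta x,\qquad\beta(y)=\delta^{-1}\,(dG_0)_p^{-1}\big(y-G_0(p)\big).\]
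As $\delta\to0$, the composite $\beta\circ G_0\circ\alpha$ tends to the identity. Fix $\delta$ so small that this composite is within $\eta/2$ of the identity on $K$ and maps $K$ into $\inte K'$, and also so that
\[\alpha(K)\cap B_0=\emptyset,\qquad\beta^{-1}(K')\cap B_1=\emptyset.\]

We apply Theorem \ref{FRthm} twice. It gives an automorphism $\Phi$ which is close to $\alpha$ on $K$, and is close on $U$ to an affine bijection $U\to B_0$. It also gives an automorphism $\Psi$ which is close to $\beta$ on $\beta^{-1}(K')$ and maps $B_1$ into $\inte U$. Put
\[H=\Psi\circ G_0\circ\Phi,\qquad\Gamma=\Phi^{-1}(\Gamma_0).\]
If the approximations are good enough, then $|H-\id|<\eta$ on $K$ and $|\Gamma|\subset\inte U$. The cycle $\Gamma$ is essential for $H$ by Lemma \ref{inv}, and $H(|\Gamma|)\subset\Psi(B_1)\subset\inte U$.
\end{proof}

\section{Confining submersions}

We now prove the two statements which make up one step of the construction of $E$. The first produces a modification through which no large submersion can pass. The second produces a finite set which forces submersions to behave as if they did pass through it.

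\subsection{A modification with many essential cycles}

\begin{prop}\label{pinch}
Suppose given positive numbers $\rho,R,\eps$, radii $0<r<r'$, and a finite set $Q\subset D(\rho)$. Then there is a modification $G$ with the following properties.
\begin{itemize}
\item[(i)] It fixes each point of $Q$, and $|G-\id|\leq\eps$ on $D(\rho+2)$.
\item[(ii)] Let $\varphi\colon B(r')\to D(R)$ be holomorphic, with $|\varphi(0)|\leq\rho$ and $\nu(d\varphi_0)\geq1/2$. If $G\circ\varphi$ is a limit of submersions $B(r')\to\bC^n$, then $|\varphi|<\rho+2$ on the closure of $B(r)$.
\end{itemize}
\end{prop}

\begin{proof}
Write $D=D(\rho+2)$. Let $\cF$ be the set of holomorphic maps $\varphi\colon B(r')\to D(R)$ satisfying
\[|\varphi(0)|\leq\rho,\qquad\nu(d\varphi_0)\geq1/2,\qquad\max_{|x|\leq r}|\varphi(x)|\geq\rho+2.\]
It is compact by Montel's theorem. If it is empty we take $G=\id$.

By the maximum principle, each $\varphi\in\cF$ takes a value outside $D$. By compactness there is a number $\rho'>\rho+2$ such that each $\varphi\in\cF$ takes a value outside $D(\rho')$. The regular points of $\varphi$ form a connected dense set containing the origin, so one of them is mapped to the sphere of radius $\rho'$. Lemma \ref{finite} now gives distinct points $a_1,\dots,a_J$ on this sphere, and closed balls $U_j$ of some radius $\delta$ about them, such that each $\varphi\in\cF$ has a section over $\inte U_j$ for some $j$. Since the $a_j$ are extreme points of $D(\rho')$, we can decrease $\delta$ so that each $U_j$ is disjoint from the convex hull of
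\[D\cup\bigcup_{i\neq j}U_i.\]

We prove the following statement by induction on $j=0,\dots,J$.
\begin{itemize}
\item[$(*_j)$] For each $\eta>0$ there is a modification $G$ such that $|G-\id|<\eta$ on $D\cup\bigcup_{i>j}U_i$, and such that for each $i\leq j$ there is an essential cycle $\Gamma_i$ for $G$ with $|\Gamma_i|$ and $G(|\Gamma_i|)$ contained in $\inte U_i$.
\end{itemize}
For $j=0$ we take the identity. Let $j\geq1$, and let $K$ be a compact convex neighbourhood of $D\cup\bigcup_{i\neq j}U_i$ disjoint from $U_j$. Take a map $G$ from $(*_{j-1})$ with error less than $\eta/2$. If the error is small enough, then $G$ maps $D\cup\bigcup_{i>j}U_i$ into $K$, and has a section $\sigma$ with values in $\inte U_j$ over the open ball of radius $\delta/2$ about $a_j$.

Apply Lemma \ref{move} to $K$ and the closed ball of radius $\delta/3$ about $a_j$. We obtain a modification $H$, as close as we like to the identity on $K$, and an essential cycle $\Gamma$ for $H$. By Lemma \ref{inv}(iii), the cycle $\Gamma_j=\sigma(\Gamma)$ is essential for $H\circ G$, and both its support and its image lie in $\inte U_j$. For $i<j$, the map $G$ sends a neighbourhood of $|\Gamma_i|$ into $\inte U_i\subset K$. So if $H$ is close enough to the identity on $K$, then $\Gamma_i$ is essential for $H\circ G$ by Lemma \ref{inv}(i), and its image stays in $\inte U_i$. Thus $H\circ G$ satisfies $(*_j)$.

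Take $G$ from $(*_J)$. We correct it so that it fixes $Q$. Choose linear co-ordinates $z_1,\dots,z_n$, each of which is injective on $Q$. When $\eta$ is small, we can move each point $G(q)$ back to $q$, one co-ordinate at a time, using shears $z_i\mapsto z_i+p_i(z_{i+1})$. Here indices are read modulo $n$, and the $p_i$ are Lagrange interpolation polynomials. The resulting automorphism tends to the identity as $\eta\to0$. Composing $G$ with it, we obtain a modification satisfying (i), for which the cycles $\Gamma_j$ remain essential by Lemma \ref{inv}(ii).

Finally, Lemma \ref{obs} shows that $G\circ\varphi$ is not a limit of submersions for any $\varphi\in\cF$. This is (ii).
\end{proof}

\subsection{A finite set of obstacles}

The next proposition is our version of the key lemma of Rosay and Rudin \cite[Lemma 4.3]{RR}. The additional feature is that the finite set avoids $G(D(R))$.

\begin{prop}\label{confine}
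In the situation of Proposition \ref{pinch}, assume that $\rho\geq1$, $R\geq\rho+2$ and $\eps\leq1/4$. Put $S=G(D(R))$, and let $\rho^+$ be any number such that $S\subset\inte D(\rho^+-1)$. Then $D(\rho+1)\subset S$, and there is a finite set
\[A\subset D(\rho^+-1)\setminus S\]
with the following property. If $F\colon B(r')\to D(\rho^++3)\setminus A$ is a submersion with $|F(0)|\leq\rho-1$ and $\nu(dF_0)\geq1$, then $F(B(r))\subset D(\rho+3)$.
\end{prop}

\begin{proof}
Let $\sigma$ be the section of $G$ given by Lemma \ref{nearid}. Its values lie in $D(R)$, and $S$ is closed, so $D(\rho+1)\subset S$.

Let $\cF$ be the closure of the set of submersions $F\colon B(r')\to D(\rho^++3)$ satisfying
\begin{equation}\label{bad}
|F(0)|\leq\rho-1,\qquad\nu(dF_0)\geq1,\qquad\max_{|x|\leq r}|F(x)|\geq\rho+3.
\end{equation}
This set is compact, and all its members satisfy \eqref{bad}. In particular they are non-degenerate.

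We claim that no $F\in\cF$ takes all its values in $S$. Otherwise (M2) gives $F=G\circ\varphi$ with $\varphi\colon B(r')\to D(R)$ holomorphic. By (M1) we have $\varphi=\sigma\circ F$ near the origin, so Lemma \ref{nearid} gives $|\varphi(0)|\leq\rho$ and $\nu(d\varphi_0)\geq1/2$. Since $F$ is a limit of submersions, Proposition \ref{pinch} shows that $|\varphi|<\rho+2$, and hence $|F|<\rho+3$, on the closure of $B(r)$. This contradicts \eqref{bad}.

The image of each $F\in\cF$ is thus a connected set which meets both $S$ and its complement. It must therefore meet the open set $\Sigma=\inte D(\rho^+-1)\setminus S$. Since regular points are dense, $F$ has one in $F^{-1}(\Sigma)$. Lemma \ref{finite} gives a finite set $A\subset\Sigma$ which meets the image of every member of $\cF$. A submersion as in the statement avoids $A$, so it violates the last inequality of \eqref{bad}.
\end{proof}

\section{Sprays on complements of finite sets}\label{sprays}

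The spray of Theorem \ref{main} will be a limit of sprays on complements of finite sets. In this section we define the class of sprays to be used, and prove that it is stable under perturbation and has an approximation property. Put $N=2n$, and write $T(k)\subset\bC^N$ for the closed ball of radius $k$ about the origin.

\subsection{Definition and stability}

\begin{defn}
Let $Q\subset\bC^n$ be a non-empty finite set. Let $\Omega\subset\bC^n$ and $\Theta\subset\bC^N$ be open balls about the origin, possibly of infinite radius. A holomorphic map $s\colon\Omega\times\Theta\to\bC^n$ is a \emph{$Q$-spray} if the following conditions hold for all $(y,t)\in\Omega\times\Theta$.
\begin{itemize}
\item[(S1)] We have $s(y,0)=y$, and if $y\in Q$ then $s(y,t)=y$.
\item[(S2)] If $y\notin Q$, then $s(y,t)\notin Q$ and $\partial_ts(y,0)$ is surjective.
\item[(S3)] If $y\in Q$, then $\partial_ys(y,t)$ is invertible, and for each non-zero $v\in\bC^n$ the linear map $\tau\mapsto\partial_t\partial_ys(y,0)(\tau,v)$ from $\bC^N$ to $\bC^n$ is surjective.
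\end{itemize}
We call $s$ \emph{entire} if its domain is $\bC^n\times\bC^N$.
\end{defn}

Condition (S3) is the infinitesimal form of (S2). Its purpose is to make (S2) stable.

\begin{lemma}\label{stable}
Let $s$ be an entire $Q$-spray. Let $C$ and $C'$ be sets of the form $D(\rho)\times T(k)$, with $C'\subset\inte C$. Then any entire map which satisfies {\rm(S1)}, and is close enough to $s$ on $C$, satisfies {\rm(S2)} at all points of $C'$.
\end{lemma}

\begin{proof}
Suppose not. Then there are maps $s_j$ satisfying (S1) and converging to $s$ on $C$, and points $(y_j,t_j)\in C'$ with $y_j\notin Q$ at which $s_j$ violates (S2). We may assume that these points converge to a point $(y,t)$. If $y\notin Q$, then $s$ violates (S2) at $(y,t)$. So $y\in Q$, and we may assume that $(y_j-y)/|y_j-y|$ converges to a unit vector $v$.

Suppose that $s_j(y_j,t_j)\in Q$ for infinitely many $j$. These values tend to $y$, so eventually they are equal to $y=s_j(y,t_j)$. Taking difference quotients gives $\partial_ys(y,t)v=0$, contrary to (S3).

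Otherwise $\partial_ts_j(y_j,0)$ fails to be surjective for infinitely many $j$. Since $\partial_ts_j(y,0)=0$, the maps $|y_j-y|^{-1}\partial_ts_j(y_j,0)$ converge to $\partial_t\partial_ys(y,0)(\,\cdot\,,v)$. This limit is then not surjective, which again contradicts (S3).
\end{proof}

\subsection{The Oka principle for stratified bundles}

We use the following theorem of Forstneri\v{c}; see \cite{F10} or \cite[Theorem 5.4.4]{Book}.

\begin{thm}[\cite{F10}]\label{oka}
Let $\pi\colon Z\to X$ be a holomorphic submersion onto a Stein manifold. Suppose there are closed analytic subsets $X=X_0\supset X_1\supset\dots\supset X_l=\emptyset$ such that each difference $X_i\setminus X_{i+1}$ is smooth, and over each of its connected components $\pi$ is a holomorphic fibre bundle with Oka fibre. Let $K\subset X$ be compact and $\cO(X)$-convex. Then any continuous section of $\pi$ which is holomorphic near $K$ can be uniformly approximated on $K$ by global holomorphic sections.
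\end{thm}

We recall also that homogeneous spaces of complex Lie groups are Oka, as are complements in affine space of algebraic subsets of codimension at least two, and products of Oka manifolds \cite[Chapter 5]{Book}.

\subsection{Approximation by entire sprays}

\begin{prop}\label{approx}
Entire $Q$-sprays exist. Moreover, any $Q$-spray whose domain contains a set $C=D(\rho)\times T(k)$ can be uniformly approximated on $C$ by entire $Q$-sprays.
\end{prop}

\begin{proof}
We first express $Q$-sprays as sections of a submersion. There is a polynomial map $g\colon\bC^n\to\bC^n$ whose zero set is $Q$ and whose differential is invertible there. Indeed, if the co-ordinate $z_1$ is injective on $Q$, we can take
\[g=\big(p_1(z_1),\ z_2-p_2(z_1),\ \dots,\ z_n-p_n(z_1)\big)\]
for suitable polynomials $p_i$. Let $\cB$ be the vector space of bilinear maps $\bC^N\times\bC^n\to\bC^n$. A holomorphic map $s$ on $\Omega\times\Theta$ satisfies (S1) precisely when it can be written as
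\begin{equation}\label{form}
s(y,t)=y+a(y,t)\big(t,g(y)\big)
\end{equation}
with $a\colon\Omega\times\Theta\to\cB$ holomorphic. To obtain this expression, write $s-y=\sum_j t_jb_j$, where $b_j(y,t)=\int_0^1(\partial_{t_j}s)(y,ut)\,du$. The maps $b_j$ vanish when $y\in Q$, so by Cartan's Theorem B they are linear combinations of the components of $g$.

Put $X=\bC^n\times\bC^N$. Let $Z\subset X\times\cB$ be the set of triples $(y,t,a)$ satisfying the relevant one of the following conditions:
\begin{itemize}
\item[(a)] if $y\notin Q$ and $t\neq0$, then $y+a(t,g(y))\notin Q$;
\item[(b)] if $y\notin Q$ and $t=0$, then $a(\,\cdot\,,g(y))$ is surjective;
\item[(c)] if $y\in Q$ and $t\neq0$, then the map $v\mapsto v+a(t,dg_yv)$ is invertible;
\item[(d)] if $y\in Q$ and $t=0$, then $a(\,\cdot\,,v)$ is surjective for all $v\neq0$.
\end{itemize}
The map \eqref{form} is a $Q$-spray precisely when the graph of $a$ lies in $Z$.

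The set $Z$ is open. This is clear near a point with $y\notin Q$. Consider a point $(y,t,a)\in Z$ with $y\in Q$. The map $L(v)=v+a(t,dg_yv)$ is invertible, whether or not $t=0$, and so (c) holds nearby. As $(y',t',a')$ tends to $(y,t,a)$ we have
\[y'+a'(t',g(y'))=y+L(y'-y)+o(|y'-y|).\]
For $y'\neq y$ this point is close to $y$ and different from it, so (a) holds nearby. If $t=0$, then (d) holds for all nearby $a'$ by compactness of the unit sphere, and this also gives (b).

Next we check that $Z\to X$ satisfies the hypotheses of Theorem \ref{oka}, with
\[X_1=(Q\times\bC^N)\cup(\bC^n\times\{0\}),\qquad X_2=Q\times\{0\}.\]
In each of the cases (a), (b) and (c), the fibre of $Z$ is the preimage of a fixed open set under a surjective affine map on $\cB$ which depends holomorphically on the base point. So $Z$ is locally trivial over these strata. Its fibre is the product of an affine space with $\bC^n\setminus Q$, $\Sur(N,n)$ or $\GL_n(\bC)$ respectively, and is therefore Oka. In case (d), the complement of the fibre consists of those $a$ for which $\xi^{T}a(\,\cdot\,,v)=0$ for some $([\xi],[v])\in\bP^{n-1}\times\bP^{n-1}$. This is a closed algebraic subset of codimension at least $N-(2n-2)=2$, so this fibre is Oka too.

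Now suppose given a $Q$-spray whose domain contains $C$, written in the form \eqref{form}. Approximate $a$ on $C$ by a polynomial map $a'\colon X\to\cB$, so closely that its graph over $C$ lies in $Z$. After adding a small general constant to $a'$, we can assume that its graph over $\bC^n\times\{0\}$ also lies in $Z$. Indeed, for each $y\notin Q$ the constants which violate (b) have codimension $N-n+1>n$ in $\cB$, and for each of the finitely many $y\in Q$ those which violate (d) have positive codimension.

Let $O$ be the set of points $(y,t)\in X$ such that the graph of $a'$ lies in $Z$ over the whole segment from $(y,0)$ to $(y,t)$. It is an open neighbourhood of the closed set $C\cup(\bC^n\times\{0\})$. For each $(y,t)$, the numbers $u\in(0,1]$ with $(y,ut)\in O$ form a non-empty interval. A partition of unity therefore gives a continuous function $\chi\colon X\to(0,1]$, equal to $1$ near $C\cup(\bC^n\times\{0\})$, such that $(y,\chi(y,t)t)\in O$ everywhere. By bilinearity,
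\[(y,t)\longmapsto\chi(y,t)\cdot a'\big(y,\chi(y,t)\,t\big)\]
is a continuous section of $Z\to X$. It agrees with $a'$ near $C$. Theorem \ref{oka} approximates it on $C$ by holomorphic sections, and these give the required entire $Q$-sprays.

The same argument with $C$ empty, starting from any polynomial map $a'$, proves that entire $Q$-sprays exist.
\end{proof}

\section{The discrete set}

We now combine the two previous sections to construct the set $E$ together with its spray. We then prove the theorems of the introduction, and finish by discussing the range of dimensions.

\subsection{The inductive construction}

Put $r_k=1-2^{-k}$. We construct numbers $\rho_k$ with $\rho_{k+1}>\rho_k+1$, finite sets $E_1\subset E_2\subset\cdots$, entire $E_k$-sprays $s_k$, and positive numbers $\delta_k\leq\delta_{k-1}/2$, where $\delta_0=1$. Write
\[C_k=D(\rho_k)\times T(k)\]
for $k\geq1$, and $C_0=C_{-1}=\emptyset$. The following conditions will hold for all $k\geq1$.

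\begin{itemize}
\item[(I1)] Both $E_k$ and $s_k(C_{k-1})$ are contained in $D(\rho_k-1)$.
\item[(I2)] Any entire map which satisfies (S1) for $E_k$, and is within $2\delta_k$ of $s_k$ on $C_{k-1}$, satisfies (S2) for $E_k$ on $C_{k-2}$.
\item[(I3)] We have $|s_{k+1}-s_k|<\delta_k$ on $C_{k-1}$, and $E_{k+1}\cap D(\rho_k)=E_k$.
\item[(I4)] If $F\colon B(r_{k+1})\to D(\rho_{k+1}+3)\setminus E_{k+1}$ is a submersion with $|F(0)|\leq\rho_k-1$ and $\nu(dF_0)\geq1$, then $F(B(r_k))\subset D(\rho_k+3)$.
\end{itemize}

We start with $\rho_1=2$, $E_1=\{0\}$ and any entire $E_1$-spray $s_1$. Suppose that $\rho_k$, $E_k$ and $s_k$ have been chosen and satisfy (I1). Use Lemma \ref{stable} to choose $\delta_k$ satisfying (I2). Then choose $R\geq\rho_k+2$ such that
\[s_k\big(D(\rho_k+2)\times T(k+1)\big)\subset D(R).\]

Let $\eps\in(0,1/4]$, and let $G$ be the modification given by Proposition \ref{pinch} for this $R$ and $\eps$, with
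\[\rho=\rho_k,\qquad r=r_k,\qquad r'=r_{k+1},\qquad Q=E_k.\]
Let $\sigma$ be the section of $G$ from Lemma \ref{nearid}, and define
\[s'(y,t)=G\big(s_k(\sigma(y),t)\big),\qquad |y|<\rho_k+1,\quad|t|<k+1.\]
We have $|\sigma-\id|\leq\eps$, and $|G-\id|\leq\eps$ on $D(\rho_k+2)$. In view of (I1), we can therefore choose $\eps$, in terms of $s_k$ and $\delta_k$ alone, so that
\begin{equation}\label{close}
|s'-s_k|<\delta_k/2\quad\text{on }C_{k-1}.
\end{equation}

Put $S=G(D(R))$, and choose $\rho_{k+1}>\rho_k+1$ with $S\subset\inte D(\rho_{k+1}-1)$. Let $A$ be the finite set given by Proposition \ref{confine} for $\rho^+=\rho_{k+1}$, and define
\[E_{k+1}=E_k\cup A.\]
Then (I4) holds. The set $A$ is disjoint from $S$, and hence from $D(\rho_k+1)$. This gives the second part of (I3).

\begin{lemma}
The map $s'$ is an $E_{k+1}$-spray.
\end{lemma}

\begin{proof}
The points of $E_{k+1}$ with $|y|<\rho_k+1$ are those of $E_k$. The map $G$ fixes each such point $q$. By (M1) the point $\sigma(q)$ is the only preimage of $q$, so $\sigma(q)=q$ and $G^{-1}(E_k)=E_k$. Condition (S1) follows.

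Suppose that $y\notin E_k$. Then $\sigma(y)\notin E_k$, so $s_k(\sigma(y),t)\notin E_k$, and so $s'(y,t)\notin E_k$. By the choice of $R$, the map $s'$ takes values in $S$, and therefore also avoids $A$. The derivative
\[\partial_ts'(y,0)=dG_{\sigma(y)}\circ\partial_ts_k(\sigma(y),0)\]
is surjective. This proves (S2).

For $q\in E_k$ we have $\partial_ys'(q,t)=dG_q\circ\partial_ys_k(q,t)\circ dG_q^{-1}$. So (S3) for $s'$ follows from (S3) for $s_k$.
\end{proof}

By Proposition \ref{approx} we can approximate $s'$ on $C_k$ by an entire $E_{k+1}$-spray $s_{k+1}$. If the approximation is close enough, then \eqref{close} gives the first part of (I3), and the inclusion $s'(C_k)\subset S$ gives (I1) for $k+1$. This completes the induction.

\subsection{Proofs of the main results}

Put $E=\bigcup_kE_k$ and $Y=\bC^n\setminus E$. By (I1) and (I3) we have
\begin{equation}\label{disc}
E\cap D(\rho_k)=E_k
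\end{equation}
for all $k$. Since $\rho_k\to\infty$, the set $E$ is closed and discrete.

\begin{proof}[Proof of Theorem \ref{landau}]
Choose $k$ with $K\subset D(\rho_k-1)$. We show that $M=2(\rho_k+3)$ has the required property. Let $F\colon B(1)\to Y$ be a submersion with $F(0)\in K$. We may assume that $\nu(dF_0)>1$. Replacing $F(x)$ by $F(\lambda x)$, and letting $\lambda$ increase to $1$ at the end, we may also assume that $F$ is bounded.

The inclusion
\[F(B(r_l))\subset D(\rho_l+3)\]
then holds for all large $l$. If it holds for some $l>k$, then (I4) shows that it holds for $l-1$. Hence it holds for $l=k$. Since $r_k\geq1/2$, the Cauchy estimates give
\[\nu(dF_0)\leq\|dF_0\|\leq2(\rho_k+3).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (I3) the maps $s_k$ converge to an entire map $s\colon\bC^n\times\bC^N\to\bC^n$, with $|s-s_k|<2\delta_k\leq1$ on $C_{k-1}$. The limit satisfies (S1) for every set $E_k$.

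Take a point $(y,t)\in Y\times\bC^N$, and choose $k$ such that $(y,t)\in C_{k-2}$. By (I2), the derivative $\partial_ts(y,0)$ is surjective and $s(y,t)\notin E_k$. By (I1) we have $s(y,t)\in D(\rho_k)$, so \eqref{disc} shows that $s(y,t)\in Y$. Thus $s$ restricts to a dominating spray $Y\times\bC^N\to Y$. This proves (i).

If $F\colon\bC^m\to Y$ were a submersion, then the maps $x\mapsto F(\lambda x)$ would contradict Theorem \ref{landau} for large $\lambda$. This proves (ii).
\end{proof}

\subsection{The range of dimensions}\label{range}

We now allow $m$ to vary, and show that the estimate of Theorem \ref{landau} cannot hold once $m\geq3n/2$. Two known results are needed.

\begin{itemize}
\item[(a)] Let $Y$ be an Oka manifold of dimension $n$. By the jet transversality theorem \cite[Theorem 1.4]{F06}, there is a dense set of holomorphic maps $f\colon\bC^n\to Y$ such that, for each $j\geq1$, the locus where $df$ has corank at least $j$ is empty or has dimension $n-j^2$.
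\item[(b)] Given a coherent analytic sheaf on $\bC^n$, let $\Sigma_j$ be the locus where its fibre has dimension at least $j$. By a theorem of Forster and Ramspott, the sheaf is generated by $l$ global sections provided that $l\geq j+\lfloor\tfrac12\dim\Sigma_j\rfloor$ for all $j\geq1$ with $\Sigma_j\neq\emptyset$. See \cite{FRa} or \cite[Chapter 8]{Book}.
\end{itemize}

\begin{prop}
Let $Y\subset\bC^n$ be an Oka domain, let $K\subset Y$ be a compact set with non-empty interior, and let $m\geq3n/2$. Then $\nu(dF_0)$ is unbounded on the set of submersions $F$ from the unit ball of $\bC^m$ to $Y$ with $F(0)\in K$.
\end{prop}

\begin{proof}
Approximate an affine embedding of a ball into $\inte K$ by an entire map $f\colon\bC^n\to Y$ as in (a). We can assume that $f(0)\in K$ and that $df_0$ is invertible. Put $l=m-n$. For each $j\geq1$ we have
\[j+\Big\lfloor\frac{n-j^2}{2}\Big\rfloor=\Big\lfloor\frac{n+1-(j-1)^2}{2}\Big\rfloor\leq\Big\lceil\frac n2\Big\rceil\leq l.\]
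By (b), the cokernel of $df$ is generated by $l$ sections. By Cartan's Theorem B, these lift to the columns of a holomorphic $n\times l$ matrix $b$ on $\bC^n$, and $(df,b)$ is then everywhere surjective.

For $\lambda,\eps>0$ consider the map
\[F(x,u)=f(\lambda x)+\eps\, b(\lambda x)u,\qquad(x,u)\in\bC^n\times\bC^l.\]
Fix $\lambda$, and divide the last $l$ columns of $dF$ by $\eps$. As $\eps\to0$, the resulting matrix tends to $(\lambda\,df_{\lambda x},b(\lambda x))$, uniformly on the closed unit ball. So for small $\eps$ the map $F$ is a submersion from the unit ball to $Y$. It satisfies $F(0)=f(0)$ and $\nu(dF_0)\geq\lambda\,\nu(df_0)$, and $\lambda$ is arbitrary.
\end{proof}

\end{document}
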